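# Simple modules for $\mathfrak{gl}_N$ in positive characteristic and cyclotomic Schur algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Schur-Weyl duality between a reduced enveloping algebra of $\mathfrak{gl}_N$, extended by the centralizer of its nilpotent $p$-character, and a degenerate Ariki-Koike algebra. From it we obtain the dimensions of all simple $\mathfrak{gl}_N$-modules, in every characteristic $p>0$, in terms of decomposition numbers of cyclotomic Schur algebras.

**Contents.** 0. Introduction. 1. Notation. 2. Degenerate Ariki-Koike algebras and cyclotomic Schur algebras. 3. Reduced enveloping algebras. 4. The bimodule $X_n$. 5. Schur-Weyl duality for the reduced enveloping algebra. 6. Characters of simple modules. Appendix A. Proof of Lemma 6.5.

## 0. Introduction

**0.1.** Let $\Bbbk$ be an algebraically closed field of characteristic $p>0$, and put $\mathfrak g=\mathfrak{gl}_N(\Bbbk)$. Every simple $\mathfrak g$-module is a module over the reduced enveloping algebra $U_\chi$ for a unique $\chi\in\mathfrak g^*$. To find the dimensions of these modules is a long-standing problem (see [Hum98], [Jan98]).

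By [KW71] and [FP88], the problem reduces to nilpotent $\chi$. Let $\pi$ be the Jordan type of such a $\chi$. The simple $U_\chi$-modules $L_\chi(A)$ are then indexed by the fillings $A$ of the Young diagram of $\pi$ with elements of $\mathbb F_p$, up to permutations within rows [FP90].

**0.2.** For $p$ very large compared with $N$, Lusztig's conjectures on these modules are proved in [BM13], and dimension formulas in terms of Kazhdan-Lusztig polynomials are given in [BL23]. Formulas of this kind fail for smaller primes, already for $\chi=0$ [Wil17].

For $\chi=0$, there is an answer for all $p$ in terms of $p$-Kazhdan-Lusztig polynomials ([EL17], [RW22], [Sob20]). For $\chi\neq0$, there are explicit results for subregular $\chi$ [Jan99], for two Jordan blocks ([NY17], [CHT25]), and for modules of minimal dimension [GT19]. To our knowledge, no formula has been available for arbitrary $\chi$ and arbitrary $p$. We give one in this paper.

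**0.3.** The method comes from Wada [Wad23]. He twists tensor space by a one-dimensional module of a shifted quantum affine algebra. He then uses defining relations for the permutation modules $M^\mu$ of the Ariki-Koike algebra to identify a quotient of the twisted space with $\bigoplus M^\mu$. This makes the cyclotomic $q$-Schur algebra a quotient of the shifted algebra.

The closest other work is the duality of Brundan and Kleshchev [BK08] for finite $W$-algebras over $\mathbb C$. We also borrow their formula for the Hecke action and their filtration argument.

The algebra $U_\chi$ is Morita equivalent to a quotient of a shifted Yangian ([BK06], [GT19]). One-dimensional modules of this quotient correspond to $U_\chi$-modules $X_0$ of minimal dimension, so we consider $X_0\otimes V^{\otimes n}$, where $V=\Bbbk^N$. In characteristic $p$, the algebra $U_\chi$ is in general too small to give the whole Schur algebra. We show that the centralizer of $\chi$ supplies the missing operators. Clifford theory then leads back to simple $U_\chi$-modules.

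**0.4.** Let $q_1\ge\dots\ge q_r$ be the column lengths of $\pi$, and fix any integers $Q_1,\dots,Q_r$. Let $(d_{\nu\lambda})$ be the decomposition matrix of the degenerate cyclotomic Schur algebra over $\Bbbk$ with these parameters, and let $(b_{\lambda\nu})$ be its inverse. Both are indexed by the $r$-partitions of a given integer.

We say that an $r$-partition $\nu$ *fits* if each $\nu^{(j)}$ has at most $q_j$ parts. It then defines the filling
$$A(\nu)_{ij}=Q_j+\nu^{(j)}_i-i .$$
With $i$ running over the rows of $\pi$ and $a$ over $\mathbb Z$, put
$$\mathcal R=\mathbb Z[\zeta_i^{\pm1},\,y_{i,a}]/(y_{i,a+p}-\zeta_iy_{i,a}).$$
For an integer filling $B$, put $y^B=\prod_{i,j}y_{i,B_{ij}}$. The *weight* of $y^B$ is the vector of row sums of $B$. We order weights lexicographically, and call the component of largest weight the *leading term*. Put
$$\Pi_\nu=\prod_{j=1}^r\det\big(y_{i,A(\nu)_{i'j}}\big)_{1\le i,i'\le q_j},\qquad F_\lambda=\sum_{\nu\text{ fits}}b_{\lambda\nu}\,\Pi_\nu .$$

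Let $A$ be a filling with entries in $\mathbb F_p$, and write $\langle a\rangle\in\{0,\dots,p-1\}$ for the representative of $a\in\mathbb F_p$. Going down the diagram, whenever $\pi_i=\pi_{i+1}$, permute row $i+1$ so that $\sum_j\langle A_{ij}-A_{i+1,j}-1\rangle$ is as small as possible. After this, there is a unique fitting $r$-partition $\alpha$ with $p$-restricted components such that $A(\alpha)\equiv A \bmod p$. We call $\alpha$ a *reduced lift* of $A$.

**Theorem 0.5** (Theorem 6.6). *Let $p$ be any prime, and let $\alpha$ be a reduced lift of $A$. There is exactly one $r$-partition $\lambda$ of $|\alpha|$ such that $F_\lambda$ has leading term $y^{A(\alpha)}$. For this $\lambda$, we have*
$$\dim L_\chi(A)=p^{\frac12(N^2-\sum_j q_j^2)}\sum_{\nu}b_{\lambda\nu}\prod_{j=1}^r s_{\nu^{(j)}}(1^{q_j}),$$
*where $s_{\nu^{(j)}}$ is the Schur polynomial.*

Theorem 6.6 also gives the graded characters and the expansions in baby Verma modules. In the opposite direction, every $d_{\nu\lambda}$ is a composition multiplicity of equivariant $U_\chi$-modules for a suitable $\chi$ (Proposition 5.4). We also obtain a tensor product theorem for cyclotomic Schur algebras (Corollary 5.5).

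Elias and Losev [EL17] express the numbers $d_{\nu\lambda}$ by $p$-Kazhdan-Lusztig polynomials of affine type $A$. Combined with their result, Theorem 0.5 solves the problem of 0.1 in the same sense in which it is solved for $\chi=0$. As in that case, the formula is only as explicit as these polynomials are. No proof below depends on [EL17].

## 1. Notation

This section fixes the data attached to a Jordan type. All modules are finite dimensional, and modules for algebraic groups are rational.

**1.1.** Let $\pi=(\pi_1\ge\dots\ge\pi_m>0)$ be a partition of $N$, and put $r=\pi_1$. Let $m_k$ be the number of rows of length $k$. Let $V$ have a basis $v_{ij}$ indexed by the boxes $(i,j)$ of $\pi$, and put $G=\mathrm{GL}(V)$ and $\mathfrak g=\mathfrak{gl}(V)$.

Define $e\in\mathfrak g$ by $ev_{ij}=v_{i,j+1}$, where $v_{i,\pi_i+1}=0$, and put $\chi(a)=\operatorname{tr}(ea)$. Every nilpotent element of $\mathfrak g^*$ is conjugate to such a $\chi$.

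**1.2.** We grade $V=\bigoplus_jV_j$ by $\deg v_{ij}=j$. This gives a grading of $\mathfrak g$ in which $e$ has degree $1$. Put
$$\mathfrak p=\mathfrak g_{\ge0},\qquad \mathfrak m=\mathfrak g_{<0},\qquad d_\chi=\dim\mathfrak m=\tfrac12\Big(N^2-\sum_jq_j^2\Big).$$
Let $P$ be the parabolic subgroup with Lie algebra $\mathfrak p$, and let $C=\prod_j\mathrm{GL}(V_j)$ be its Levi subgroup. Note that $\chi(\mathfrak p)=0$.

Let $\mathfrak k$ be the centralizer of $e$ in $\operatorname{End}V$, and let $K$ be its group of units. Then $K$ is open in $\mathfrak k$, so it is connected with Lie algebra $\mathfrak k$. We have $K\subset P$, since $V_{\ge j}=e^{j-1}V$. We also have
$$\dim K=\sum_jq_j^2=\dim P-d_\chi .$$
The group $K$ has the Levi factor $K^{\rm red}=\prod_k\mathrm{GL}_{m_k}\subset C$, which mixes rows of equal length. Let $T\cong(\Bbbk^\times)^m$ be the maximal torus of $K^{\rm red}$ which scales the rows. We write its characters in the variables $z_1,\dots,z_m$.

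We denote Frobenius kernels by $K_s$, $P_s$, $G_s$, and Frobenius twists by $E^{(1)}$. We write $\operatorname{Dist}$ for distribution algebras and $u(\cdot)$ for restricted enveloping algebras.

**1.3.** For a fitting $r$-partition $\nu$, let $W(\nu)$ be the Weyl module of $C$ with highest weight $\nu$, regarded as a $P$-module. Put $W(\nu)=0$ if $\nu$ does not fit.

Given $Q_1,\dots,Q_r\in\mathbb Z$, let $\theta$ be the character $\prod_j\det_{V_j}^{\theta_j}$ of $P$, where $\theta_j=Q_j+q_1+\dots+q_{j-1}$.

## 2. Degenerate Ariki-Koike algebras and cyclotomic Schur algebras

Here we prove the degenerate form of Wada's presentation of $M^\mu$, and collect the facts on Schur algebras which we need.

**2.1.** Let $R$ be a commutative ring with $Q_1,\dots,Q_r\in R$, and put $f_c(x)=(x-Q_1)\cdots(x-Q_c)$. The algebra $\mathscr H=\mathscr H_{n,r}$ is generated by $R\mathfrak S_n$ and commuting elements $x_1,\dots,x_n$, with relations
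$$x_{t+1}=s_tx_ts_t+s_t,\qquad s_tx_h=x_hs_t\quad(h\ne t,t+1),\qquad f_r(x_1)=0 .$$
The elements $x_1^{a_1}\cdots x_n^{a_n}w$ with $0\le a_t<r$ and $w\in\mathfrak S_n$ form a basis [AMR06, §6]. We filter $\mathscr H$ by the degree in the $x_t$.

**2.2.** Let $\mu$ be an $r$-composition of $n$, with Young subgroup $\mathfrak S_\mu$. Put $c_t=k$ if $\sum_{j<k}|\mu^{(j)}|<t\le\sum_{j\le k}|\mu^{(j)}|$. Define
$$m_\mu=\prod_{t=1}^n\prod_{k>c_t}(x_t-Q_k)\cdot\sum_{w\in\mathfrak S_\mu}w,\qquad M^\mu=\mathscr Hm_\mu .$$
Let $\mathcal I^\mu$ be the left ideal generated by
$$w-1\quad(w\in\mathfrak S_\mu),\qquad f_{c_t}(x_1)s_1s_2\cdots s_{t-1}\quad(1\le t\le n).$$
Let $\mathcal B^\mu$ be the set of elements $wx_1^{a_1}\cdots x_n^{a_n}$, where $0\le a_t<c_t$ and $w$ runs over representatives of $\mathfrak S_n/\mathfrak S_\mu$.

**Proposition 2.3** (cf. [Wad23, Theorem 3.8]). *We have $M^\mu\cong\mathscr H/\mathcal I^\mu$, and $\mathcal B^\mu$ gives a basis of this module.*

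*Proof.* Clearly $wm_\mu=m_\mu$ for $w\in\mathfrak S_\mu$. For $k>c_t$, the factor $\prod_{h:\,c_h<k}(x_h-Q_k)$ of $m_\mu$ is symmetric in $x_1,\dots,x_t$ and divisible by $x_1-Q_k$. It therefore commutes with $s_1,\dots,s_{t-1}$. Hence $f_{c_t}(x_1)s_1\cdots s_{t-1}m_\mu$ is a multiple of $f_r(x_1)=0$, and so $\mathcal I^\mu m_\mu=0$.

The element $s_{t-1}\cdots s_1f_{c_t}(x_1)s_1\cdots s_{t-1}$ of $\mathcal I^\mu$ equals $x_t^{c_t}$ plus terms of lower degree. Since $(c_t)$ is $\mathfrak S_\mu$-invariant, induction on the degree shows that $\mathcal B^\mu$ spans $\mathscr H/\mathcal I^\mu$.

The top degree parts of the elements of $\mathcal B^\mu m_\mu$ are sums over pairwise disjoint subsets of the basis in 2.1. These elements are therefore linearly independent. ∎

**2.4.** Take integers $m'_k\ge\max(m_k,n)$. The cyclotomic Schur algebra is $\mathscr S=\operatorname{End}_{\mathscr H}(\bigoplus_\mu M^\mu)$, where $\mu$ runs over the $r$-compositions of $n$ with $m_k'$ parts in the $k$-th component. The following theorem is due to [DJM98]. For the degenerate case, see [AMR06, §6], [BK08, §6] and [SW24].

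**Theorem 2.5.**

(i) *The algebra $\mathscr S$ and its Weyl modules $\Delta(\nu)$, indexed by the $r$-partitions of $n$, are $R$-free and compatible with base change.*

(ii) *Over a field, $\Delta(\lambda)$ has a simple head $L(\lambda)$ of highest weight $\lambda$, and these are all the simple modules. The matrix $d_{\nu\lambda}=[\Delta(\nu):L(\lambda)]$ is unitriangular and does not depend on the $m'_k$.*

(iii) *Over $\mathbb Q(Q_1,\dots,Q_r)$ with indeterminates $Q_j$, the algebra $\mathscr H$ is split semisimple. Its simple module $S(\nu)$ is induced from the Specht modules of shapes $\nu^{(j)}$, taken in any order, on which the $x_t$ act as $Q_j$ plus Jucys-Murphy elements. Moreover, $\Delta(\nu)\cong\operatorname{Hom}_{\mathscr H}(S(\nu),\bigoplus_\mu M^\mu)$.*

**2.6.** Let $\Lambda_n(m)$ be the set of $\mu\in\mathbb Z_{\ge0}^m$ with sum $n$. We regard $\mu$ as the $r$-composition whose $k$-th component lists, from top to bottom, the $\mu_i$ with $\pi_i=k$. Let $\varepsilon\in\mathscr S$ be the projection onto the corresponding summands, and put
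$$\mathscr S_\pi=\varepsilon\mathscr S\varepsilon=\operatorname{End}_{\mathscr H}\Big(\bigoplus_{\mu\in\Lambda_n(m)}M^\mu\Big).$$
Over a field, the nonzero modules $\varepsilon L(\lambda)$ are the distinct simple $\mathscr S_\pi$-modules.

## 3. Reduced enveloping algebras

We now recall Premet's theorem and describe the simple $K$-equivariant modules.

**3.1.** Put $U_\chi=U(\mathfrak g)/(a^p-a^{[p]}-\chi(a)^p)$. Its subalgebra $U_\chi(\mathfrak m)$ is local, with maximal ideal generated by $\mathfrak m_\chi=\{a-\chi(a)\mid a\in\mathfrak m\}$. For a $U_\chi$-module $X$, put
$$\operatorname{Wh}X=\{\xi\in X\mid\mathfrak m_\chi\xi=0\}.$$

**Theorem 3.2** ([Pre95]; see [GT19, §2] for this choice of $\mathfrak m$). *Every $U_\chi$-module $X$ is free over $U_\chi(\mathfrak m)$. In particular, $\operatorname{Wh}$ is exact and $\dim X=p^{d_\chi}\dim\operatorname{Wh}X$.*

**3.3.** Let $\mathcal E$ be the category of $U_\chi$-modules with an action of $K$ such that the action map of $\mathfrak g$ is $K$-equivariant and the two actions of $\mathfrak k$ agree.

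For a $P$-module $Y$, put $I(Y)=\operatorname{Hom}_{u(\mathfrak p)}(U_\chi,Y)$. This is an object of $\mathcal E$, with $(af)(u)=f(ua)$ and $(gf)(u)=g\,f(\operatorname{Ad}(g^{-1})u)$. The functor $I$ is exact.

Evaluation at $1$ commutes with $\mathfrak p$ and with $K$. By the PBW theorem, it restricts to a bijection
$$\operatorname{Wh}I(Y)\xrightarrow{\ \sim\ }Y.\tag{3.3.1}$$
We have the tensor identity $I(Y)\otimes V\cong I(Y\otimes V)$, which is compatible with evaluation. We also have the usual comparison of coinduction with induction [FS91], which is compatible with $T$:
$$I(Y)\cong U_\chi\otimes_{u(\mathfrak p)}\big(Y\otimes\det(\mathfrak g/\mathfrak p)^{1-p}\big).\tag{3.3.2}$$

The next proposition is Clifford theory, in the manner of the theorems of Curtis and Steinberg. Equivariant simple modules are also used in [BL23].

**Proposition 3.4.** *Every simple $U_\chi$-module $L$ extends to an object of $\mathcal E$. Fix one extension for each $L$. Then the distinct simple objects of $\mathcal E$ are the $L\otimes E^{(1)}$, where $E$ is a simple $K^{\rm red}$-module and $\mathfrak g$ acts trivially on $E^{(1)}$.*

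*Proof.* Since $K$ is connected, it preserves the annihilator of $L$, and we obtain a homomorphism $K\to\mathrm{PGL}(L)$. As $\Bbbk[K]$ is factorial, this lifts to a morphism of varieties $\sigma:K\to\mathrm{GL}(L)$ with $\sigma(1)=1$. The function $\sigma(g)\sigma(h)\sigma(gh)^{-1}$ is a unit on $K\times K$, and it equals $1$ on both factors. By Rosenlicht's lemma on units it is $1$, so $\sigma$ is a homomorphism.

For $a\in\mathfrak k$, the operator $d\sigma(a)-a$ commutes with $\mathfrak g$, so it is a scalar $\kappa(a)$. We have $\kappa(a)^p=\kappa(a^{[p]})$, because $\chi(\mathfrak k)=0$. Thus $\kappa$ vanishes on nilpotent elements and takes values in $\mathbb F_p$ on idempotents. Hence $\kappa$ is the differential of a product of determinants of the groups $\mathrm{GL}_{m_k}$. Twisting $\sigma$ by the inverse of this character gives the required extension.

Let $X\in\mathcal E$ be simple, and let $L\subset X$ be a simple $\mathfrak g$-submodule. The Lie algebra $\mathfrak k$ acts trivially on the $K$-module $\operatorname{Hom}_{\mathfrak g}(L,X)$, so this module has the form $E^{(1)}$. The natural map $L\otimes E^{(1)}\to X$ is injective, hence bijective. The subobjects of $L\otimes E^{(1)}$ correspond to the $K$-submodules of $E$, and simple $K$-modules factor through $K^{\rm red}$. This gives the classification. ∎

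## 4. The bimodule $X_n$

In this section we twist tensor space by a module of minimal dimension and identify the result with permutation modules.

**4.1.** Let $\Omega=\sum_{a,b}E_{ab}\otimes E_{ba}$, where the $E_{ab}$ are the matrix units. For $X\in\mathcal E$, number the factors of $X\otimes V^{\otimes n}$ by $0,1,\dots,n$. The place permutations and the operators $x_t=\sum_{0\le h<t}\Omega_{ht}$ satisfy the relations in 2.1 other than $f_r(x_1)=0$ [AS98]. They commute with $\mathfrak g$ and with $K$.

Write $\Omega=\Omega^++\Omega^-$, where $\Omega^+\in\mathfrak p\otimes\mathfrak g$ and $\Omega^-\in\mathfrak m\otimes\mathfrak g$. Let $\gamma$ act on $V_j$ by the scalar $q_1+\dots+q_{j-1}$. A subscript $t$ indicates the action on the $t$-th factor.

**Lemma 4.2** (cf. [BK08, §3]). *On $\operatorname{Wh}(I(Y)\otimes V^{\otimes n})=Y\otimes V^{\otimes n}$, we have*
$$x_t=e_t-\gamma_t+\sum_{0\le h<t}\Omega^+_{ht}-\sum_{h>t}\Omega^-_{ht}.$$
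*In particular, $x_t-e_t$ is homogeneous of degree $0$.*

*Proof.* Every summand of $x_t$ other than $\Omega^-_{0t}$ commutes with evaluation at $1$. For $\xi\in\operatorname{Wh}(I(Y)\otimes V^{\otimes n})$ and $a\in\mathfrak m$, we have $a_0\xi=\chi(a)\xi-\sum_{h\ge1}a_h\xi$. Summing over $E_{ab}\in\mathfrak m$, we also have $\sum\chi(E_{ab})E_{ba}=e$ and $\sum E_{ba}E_{ab}=\gamma$. Hence
$$\Omega^-_{0t}\,\xi=\Big(e_t-\gamma_t-\sum_{h\ge1,\,h\ne t}\Omega^-_{ht}\Big)\xi,$$
and the formula follows. ∎

**4.3.** Put
$$X_n=I(\theta)\otimes V^{\otimes n},\qquad \mathbb V_n=\operatorname{Wh}X_n=\theta\otimes V^{\otimes n}.$$
On the subspace $V_{j_1}\otimes\dots\otimes V_{j_n}$ of $\mathbb V_n$, Lemma 4.2 reads
$$x_t=e_t+Q_{j_t}+\sum_{h<t,\ j_h\le j_t}(h,t)-\sum_{h>t,\ j_h>j_t}(h,t).\tag{4.3.1}$$
In particular, $f_r(x_1)$ kills $\mathbb V_1$. By Theorem 3.2 it kills $X_1$, and hence also $X_n=X_1\otimes V^{\otimes(n-1)}$. Thus $\mathscr H$ acts on $X_n$.

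The operators (4.3.1) therefore satisfy the relations of $\mathscr H$ for all primes and all integers $Q_j$. It follows that they satisfy them over $\mathbb Z[Q_1,\dots,Q_r]$. So the $\mathscr H$-module $\mathbb V_n$ is defined over any $R$.

Let $\mathbb V_n^\mu$ be the span of the basis tensors which have $\mu_i$ factors from row $i$ for each $i$. Over $\Bbbk$, these are the $T$-weight spaces.

**Proposition 4.4.** *For any $R$ and any $\mu\in\Lambda_n(m)$, we have $\mathbb V_n^\mu\cong M^\mu$ as $\mathscr H$-modules. Hence $\operatorname{End}_{\mathscr H}(\mathbb V_n)=\mathscr S_\pi$.*

*Proof.* Let $v_\mu$ be the tensor product of the $v_{i1}^{\otimes\mu_i}$, taken in the order of 2.6. It is fixed by $\mathfrak S_\mu$, and its $t$-th factor comes from a row of length $c_t$.

By (4.3.1), we have $(x_1-Q_j)(v_{ij}\otimes\xi)=v_{i,j+1}\otimes\xi$ for $\xi\in V_1^{\otimes(n-1)}$. Thus $f_{c_t}(x_1)s_1\cdots s_{t-1}v_\mu=0$, and Proposition 2.3 gives a homomorphism $M^\mu\to\mathbb V_n^\mu$.

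The top degree parts of the elements of $\mathcal B^\mu v_\mu$ are the vectors $we_1^{a_1}\cdots e_n^{a_n}v_\mu$. These are exactly the basis tensors of $\mathbb V^\mu_n$, so the homomorphism is bijective. ∎

Let $\mathcal E_n\subset\mathcal E$ be the full subcategory of subquotients of direct sums of copies of $X_n$.

**Lemma 4.5.** *For every simple $X\in\mathcal E$, there are $k,n\ge0$ such that $X\otimes\det^{pk}\in\mathcal E_n$.*

*Proof.* The module $Y=X_0^*\otimes X$ has $p$-character zero. It is therefore a module for the closed subgroup scheme $G_1K\cong(G_1\rtimes K)/K_1$ of $G$. It embeds into a sum of copies of $\Bbbk[G_1K]$, which is a quotient of $\Bbbk[G]$. Hence $Y\otimes\det^{pk}$ is a subquotient of a sum of tensor powers of $V$ for large $k$. Since $X$ is simple and embeds into $X_0\otimes Y$, the lemma follows. ∎

## 5. Schur-Weyl duality for the reduced enveloping algebra

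We next construct a finite $W$-algebra with divided powers and show that it surjects onto $\mathscr S_\pi$.

**5.1.** Fix $s\ge1$. In the smash product $U_\chi\#\operatorname{Dist}(K_s)$, the elements $1\#a-a\#1$ with $a\in\mathfrak k$ commute with $U_\chi$, and their span is stable under the adjoint action of $K$. The quotient by the ideal which they generate is therefore
$$\mathbb U_s=U_\chi\otimes_{u(\mathfrak k)}\operatorname{Dist}(K_s).$$
This algebra acts on every object of $\mathcal E$. Since $P_1\cap K_s=K_1$, it has the subalgebra
$$\mathbb P_s=u(\mathfrak p)\otimes_{u(\mathfrak k)}\operatorname{Dist}(K_s)=\operatorname{Dist}(P_1K_s)\subset\operatorname{Dist}(P_s),$$
of dimension $p^{\dim P+(s-1)\dim K}$. Multiplication $\mathbb P_s\otimes U_\chi(\mathfrak m)\to\mathbb U_s$ is surjective, and it is bijective by dimensions. We identify $\mathbb U_s/\mathbb U_s\mathfrak m_\chi$ with $\mathbb P_s$, and put
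$$\mathbb W_s=\operatorname{Wh}(\mathbb U_s/\mathbb U_s\mathfrak m_\chi)=\{w\in\mathbb P_s\mid\mathfrak m_\chi w\subset\mathbb U_s\mathfrak m_\chi\}.$$
This is a subalgebra of $\mathbb P_s$, equal to $\operatorname{End}_{\mathbb U_s}(\mathbb U_s/\mathbb U_s\mathfrak m_\chi)^{\rm opp}$. By Theorem 3.2 and 1.2, we have
$$\dim\mathbb W_s=p^{-d_\chi}\dim\mathbb P_s=p^{s\dim K}.\tag{5.1.1}$$

By Theorem 3.2, the functor $\operatorname{Wh}=\operatorname{Hom}_{\mathbb U_s}(\mathbb U_s/\mathbb U_s\mathfrak m_\chi,-)$ is exact and faithful. It is therefore an equivalence from $\mathbb U_s$-modules to $\mathbb W_s$-modules. Under (3.3.1), the algebra $\mathbb W_s$ acts on $Y$ through its inclusion into $\operatorname{Dist}(P)$.

The grading in 1.2 comes from a cocharacter of $P$, so it grades $\operatorname{Dist}(P)$ and every $P$-module. Let $\operatorname{gr}\mathbb W_s$ be the span of the top homogeneous components of the elements of $\mathbb W_s$.

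**Proposition 5.2.** *We have $\operatorname{gr}\mathbb W_s=\operatorname{Dist}(K_s)$.*

*Proof.* Let $\bar w$ be the top component of $w\in\mathbb W_s$. For every $P$-module $Y$, the element $w$ commutes with $x_1$ on $Y\otimes V$. By Lemma 4.2, $\bar w$ commutes with $1\otimes e$ there.

This says that the distribution $\bar w$ kills $\phi(g)\,(ge-eg)_{ab}$ for all $a,b$ and all matrix coefficients $\phi$ of $P$-modules. Such $\phi$ span $\Bbbk[P]$, and the linear forms $(ge-eg)_{ab}$ generate the ideal of $K$. Hence
$$\bar w\in\operatorname{Dist}(K)\cap\operatorname{Dist}(P_s)=\operatorname{Dist}(K_s).$$
Equality follows from (5.1.1). ∎

**Theorem 5.3.** *For large $s$, the homomorphism $\mathbb W_s\to\operatorname{End}_{\mathscr H}(\mathbb V_n)=\mathscr S_\pi$ is surjective. The functor $\operatorname{Wh}$ gives an equivalence from $\mathcal E_n$ to the category of $\mathscr S_\pi$-modules.*

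*Proof.* The space $(\mathfrak k^{\otimes n})^{\mathfrak S_n}$ is spanned by the $g^{\otimes n}$ with $g\in K$, because $K$ is dense in $\mathfrak k$. As $K$ is connected, we can take $s$ so large that $\operatorname{Dist}(K_s)$ and $K$ span the same algebras of operators on $\theta\otimes V^{\otimes n}$ and on $X_n$.

Let $\varphi\in\mathscr S_\pi$ have top homogeneous component $\bar\varphi$. By Lemma 4.2, $\bar\varphi$ commutes with $\mathfrak S_n$ and with all $e_t$, so it lies in $(\mathfrak k^{\otimes n})^{\mathfrak S_n}$. It is thus the image of a homogeneous element of $\operatorname{Dist}(K_s)$. By Proposition 5.2, this element is the top component of some $w\in\mathbb W_s$. Then $\varphi-w\in\mathscr S_\pi$ has smaller top degree, and surjectivity follows by induction.

By the choice of $s$, the category $\mathcal E_n$ consists of the $\mathbb U_s$-subquotients of sums of copies of $X_n$. The equivalence in 5.1 takes it to the category of $\mathbb W_s$-subquotients of sums of copies of $\mathbb V_n$. These are exactly the modules over the image $\mathscr S_\pi$ of $\mathbb W_s$. ∎

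For an $r$-partition $\lambda$ of $n$, let $\mathcal L(\lambda)\in\mathcal E_n$ be the object corresponding to $\varepsilon L(\lambda)$. It is simple or zero.

Put $Z(\nu)=I(\theta\otimes W(\nu))$. This object lies in $\mathcal E_n$, since $W(\nu)$ is a $P$-subquotient of a sum of copies of $V^{\otimes n}$.

**Proposition 5.4.** *In the Grothendieck group of $\mathcal E$, we have*
$$[Z(\nu)]=\sum_\lambda d_{\nu\lambda}[\mathcal L(\lambda)],\qquad[\mathcal L(\lambda)]=\sum_\nu b_{\lambda\nu}[Z(\nu)].$$

*Proof.* We must show that $\operatorname{Wh}Z(\nu)$ and $\varepsilon\Delta(\nu)$ have the same composition factors. We first work over the polynomial ring $R=\mathbb Z[Q_1,\dots,Q_r]$, with fraction field $\mathbb K$.

The tensors of degree at least $k$ span an $\mathscr H$-submodule of $\mathbb V_n$. Let $\mathbb V_n'$ be the associated graded module. On it, $x_t$ acts by (4.3.1) without the term $e_t$, and this action commutes with $C$. On tensors with $j_1\ge\dots\ge j_n$, the operator $x_t$ is $Q_{j_t}$ plus a Jucys-Murphy element of the block containing $t$. By classical Schur-Weyl duality and Theorem 2.5 (iii), we obtain
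$$\mathbb K\otimes\mathbb V_n'\cong\bigoplus_\nu W(\nu)\otimes S(\nu).$$

Each $S(\nu)$ occurs in a single degree, so $\mathscr S_\pi$ preserves the filtration. It acts on $\mathbb V'_n$ by operators which are defined over $R$ and lie in the $\mathbb K$-span of the action of $C$. This gives a homomorphism
$$\psi:\mathscr S_\pi\to(\mathfrak g_0^{\otimes n})^{\mathfrak S_n}$$
to the Schur algebra of $C$ over $R$.

Both $\psi^*W(\nu)$ and $\varepsilon\Delta(\nu)$ are $R$-free forms of $\operatorname{Hom}_{\mathscr H}(S(\nu),\mathbb K\otimes\mathbb V_n)$. Every element of $\mathscr S_\pi$ therefore has the same characteristic polynomial on them. By the Brauer-Nesbitt theorem, their specializations have the same composition factors.

Finally, over $\Bbbk$, the algebra $\mathbb W_s$ acts on $\mathbb V_n'$ through $\operatorname{Dist}(P)\to\operatorname{Dist}(C)$. So $\psi^*W(\nu)$ is the $\mathbb W_s$-module $\theta\otimes W(\nu)=\operatorname{Wh}Z(\nu)$. ∎

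The following corollary is a modular counterpart of the product theorem for canonical bases in [Iij12].

**Corollary 5.5.** *Let $\lambda$ and $\tau$ be $r$-partitions, where $\lambda$ has $p$-restricted components. Assume that $m_k=m_k'\ge|\lambda|+p|\tau|$ for all $k$. Let $E_\tau$ be the simple $K^{\rm red}$-module of highest weight $\tau$. Then*
$$\operatorname{ch}L(\lambda+p\tau)=\operatorname{ch}L(\lambda)\cdot\operatorname{ch}E_\tau^{(1)}.$$

*Proof.* Here $\varepsilon=1$, and we order weights lexicographically as $r$-compositions. Write $\mathcal L(\lambda)=L\otimes E^{(1)}$. Then $\lambda$ is the sum of the highest weight of $\theta^{-1}\otimes\operatorname{Wh}L$, which is $K^{\rm red}$-dominant, and $p$ times the highest weight of $E$. Since $\lambda$ is restricted, $E$ is one-dimensional.

Hence $\mathcal L(\lambda)\otimes E_\tau^{(1)}$ is simple. It lies in $\mathcal E_{|\lambda|+p|\tau|}$, because $E_\tau$ is a $K$-subquotient of $V^{\otimes|\tau|}$ and $V^{(1)}$ is a $G$-subquotient of $V^{\otimes p}$. Its highest weight identifies it with $\mathcal L(\lambda+p\tau)$. ∎

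## 6. Characters of simple modules

It remains to locate each $L_\chi(A)$ among the objects $\mathcal L(\lambda)$. We use the notation of 0.4.

**6.1.** We order the boxes of $\pi$ in two ways. The *row order* takes the rows from top to bottom, each from right to left. The *column order* takes the columns from right to left, each from top to bottom. Let $\mathfrak b$ and $\mathfrak b'\subset\mathfrak p$ be the corresponding algebras of upper triangular matrices.

We identify integer fillings with characters of the diagonal torus $H$. Let $\rho$ (resp. $\rho'$) be the filling with entry $-t$ in the $t$-th box of the row (resp. column) order. Let $-\eta$ be the sum of the roots of $\mathfrak m$ which are negative for $\mathfrak b$.

A *graded module* is defined as in 3.3, with $T$ in place of $K$. For an integer filling $B$, we have the graded baby Verma module
$$\widehat Z(B)=U_\chi\otimes_{u(\mathfrak b)}(B-\rho+p\eta).$$
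The term $p\eta$ only normalizes the grading.

The form $\chi$ has standard Levi form with respect to $\mathfrak b$. By [FP90] and [Jan98, §§10–11], we therefore have the following facts.

- The module $\widehat Z(B)$ has a simple head $\widehat L(B)$, which contains its whole top $T$-weight space. Every simple graded module has this form.
- We have $\widehat Z(B)\cong\widehat Z(B')$ if and only if $\widehat L(B)\cong\widehat L(B')$, if and only if $y^B=y^{B'}$.
- The module $\widehat L(B)$ is simple over $U_\chi$. We denote the underlying $U_\chi$-module by $L_\chi(B\bmod p)$. Every simple $U_\chi$-module has this form.

**6.2.** Let $\mathcal K$ be the Grothendieck group of graded modules. We let $\zeta_i$ act on it as the twist by $z_i^p$, and we give $[\widehat L(B)]$ the weight of $y^B$.

Define a linear map $\iota$ from the span of the $y^B$ to $\mathcal K$ by $\iota(y^B)=[\widehat Z(B)]$. By 6.1, $\iota(y^B)$ is $[\widehat L(B)]$ plus terms of smaller weight. Thus $\iota$ is injective and preserves leading terms. Put
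$$\Theta=\prod_{j=1}^r\ \prod_{1\le i<i'\le q_j}(1-\zeta_{i'}/\zeta_i).$$
Its leading term is $1$.

**Proposition 6.3.** *For a fitting $r$-partition $\nu$, we have $\Theta\,[Z(\nu)]=\iota(\Pi_\nu)$. Consequently $\Theta\,[\mathcal L(\lambda)]=\iota(F_\lambda)$ for every $\lambda$.*

*Proof.* Let $P'\supset H$ be a parabolic subgroup on whose Lie algebra $\chi$ vanishes. Induction from $P'_1H$-modules to graded modules is exact, so the class of an induced module depends only on the $H$-character of the inducing module.

Let $\delta$ be the sum of the roots of $\mathfrak m$. We have
$$\delta_{ij}=\sum_{k>j}q_k-\sum_{k<j}q_k,\qquad\rho'_{ij}=-i-\sum_{k>j}q_k .$$
By (3.3.2), $Z(\nu)$ is induced from the Weyl module of $C$ with highest weight
$$\nu+\theta+(1-p)\delta=A(\nu)-\rho'-p\delta .$$
The module $u(\mathfrak p)\otimes_{u(\mathfrak b')}\xi$ has character $\mathrm e^\xi\prod_\beta(1-\mathrm e^{-p\beta})/(1-\mathrm e^{-\beta})$, where $\beta$ runs over the positive roots of $C$. Weyl's character formula now gives
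$$\Theta\,[Z(\nu)]=\sum_w\operatorname{sgn}(w)\,\big[U_\chi\otimes_{u(\mathfrak b')}(wA(\nu)-\rho'-p\delta)\big],$$
where $w$ runs over the permutations within columns.

We pass from the column order to the row order by a shortest sequence of adjacent transpositions. The two orders agree on each row, so no step exchanges two boxes of the same row. Hence, at each step, $\chi$ vanishes on the minimal parabolic subalgebra containing the old and the new Borel subalgebra.

Let $\beta$ be the root which becomes positive at this step. Induce a weight $\xi$ from the old Borel subalgebra, and $\xi+(p-1)\beta$ from the new one, to this parabolic subalgebra. The two modules have the same character, so they give the same class in $\mathcal K$.

The roots $\beta$ which occur are the roots of $\mathfrak m$ that are positive for $\mathfrak b$. Their sum is $\rho-\rho'=\delta+\eta$. The $w$-th term above is therefore $\operatorname{sgn}(w)[\widehat Z(wA(\nu))]$, and the sum is $\iota(\Pi_\nu)$. The last assertion follows from Proposition 5.4. ∎

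**6.4.** Suppose that $\pi_i=\pi_{i+1}$. For an integer filling $B$, put
$$\operatorname{gap}_i(B)=\sum_j(B_{ij}-B_{i+1,j}-1),\qquad g_i(B)=\min_{\sigma\in\mathfrak S_{\pi_i}}\sum_j\langle B_{ij}-B_{i+1,\sigma(j)}-1\rangle .$$
The first number depends only on the weight of $y^B$. The second depends only on the multisets of residues in the rows. A reduced lift $\alpha$ satisfies $\operatorname{gap}_i(A(\alpha))=g_i(A(\alpha))$ by construction.

The following lemma is proved in Appendix A.

**Lemma 6.5.** *Let $F\ne0$ be a linear combination of the $\Pi_\nu$, and let $y^B$ be a monomial of largest weight in $F$. If $\pi_i=\pi_{i+1}$, then $\operatorname{gap}_i(B)\ge g_i(B)$.*

**Theorem 6.6.** *Let $A$ be a filling of $\pi$ with entries in $\mathbb F_p$, and let $\alpha$ be a reduced lift of $A$.*

(i) *There is exactly one $r$-partition $\lambda$ of $|\alpha|$ such that $F_\lambda$ has leading term $y^{A(\alpha)}$.*

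(ii) *For this $\lambda$, we have $\mathcal L(\lambda)\cong\widehat L(A(\alpha))$ as graded modules. In particular, $\mathcal L(\lambda)\cong L_\chi(A)$ as $\mathfrak g$-modules.*

(iii) *We have $\Theta\,[\widehat L(A(\alpha))]=\iota(F_\lambda)$, and*
$$\operatorname{ch}\widehat L(A(\alpha))=\operatorname{ch}X_0\cdot\sum_\nu b_{\lambda\nu}\prod_{j=1}^rs_{\nu^{(j)}}(z_1,\dots,z_{q_j}),$$
*where $\dim X_0=p^{d_\chi}$.*

*Proof.* Let $X=L\otimes E^{(1)}$ be a simple object of $\mathcal E$. Write $L\cong\widehat L(B)$ as a graded module, and let $\tau$ be the highest weight of $E$. The leading term of $[X]\in\mathcal K$ is then a single simple class, corresponding to the monomial
$$y(X)=y^B\zeta^\tau .$$
This monomial determines $L$ through its residues, and then $\tau$ through its weight. So it determines $X$. By Proposition 6.3, we have $F_\lambda=0$ if $\mathcal L(\lambda)=0$, and otherwise $F_\lambda$ has leading term $y(\mathcal L(\lambda))$.

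(i) The columns of $A(\alpha)$ are strictly decreasing, so $\Pi_\alpha$ has leading term $y^{A(\alpha)}$. We have $\Pi_\alpha=\sum_\lambda d_{\alpha\lambda}F_\lambda$ with $d_{\alpha\lambda}\ge0$, and every nonzero $F_\lambda$ has leading coefficient $1$. Hence some $F_\lambda$ has leading term $y^{A(\alpha)}$. This $\lambda$ is unique, since $y(X)$ determines $X$.

(ii) Write $\mathcal L(\lambda)=L\otimes E^{(1)}$ as above, so that $y^{A(\alpha)}=y^B\zeta^\tau$. By Lemma 4.5, $L\otimes\det^{pk}\cong\mathcal L(\lambda')$ for some $k$ and $\lambda'$. The leading term of $F_{\lambda'}$ is $y^B\zeta^{k\pi}$, which has the same residues and the same gaps as $y^B$.

Suppose that $\pi_i=\pi_{i+1}$. Applying Lemma 6.5 to $F_{\lambda'}$, we obtain
$$g_i(B)\le\operatorname{gap}_i(B)=\operatorname{gap}_i(A(\alpha))-p(\tau_i-\tau_{i+1})=g_i(B)-p(\tau_i-\tau_{i+1}).$$
Since $\tau$ is dominant for $K^{\rm red}$, this forces $\tau_i=\tau_{i+1}$. Thus $E$ is one-dimensional, and $\mathcal L(\lambda)$ is simple over $U_\chi$. Its leading term identifies it with $\widehat L(A(\alpha))$.

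(iii) This follows from (ii) and Propositions 5.4 and 6.3, since $\operatorname{ch}Z(\nu)=\operatorname{ch}X_0\cdot\operatorname{ch}W(\nu)$. ∎

**Remark 6.7.** Every simple graded module is a twist of some $\widehat L(A(\alpha))$ by a monomial in the $\zeta_i$. After expanding $\Theta^{-1}$, Theorem 6.6 (iii) therefore gives the whole inverse of the unitriangular matrix $[\widehat Z(B):\widehat L(B')]$.

**Remark 6.8.** In general $\lambda\ne\alpha$. Take $\pi=(2,1)$ and $Q_1=Q_2=0$, and let $A$ have rows $(0,-1)$ and $(-2)$. Then $\alpha=((1),\emptyset)$, and $Z(\alpha)$ has dimension $2p^2$. For $\lambda=(\emptyset,(1))$, we have $F_\lambda=\Pi_\lambda$, with leading term $y_{1,-1}y_{2,-2}y_{1,0}=y^{A(\alpha)}$. Hence $\dim L_\chi(A)=p^2$.

## Appendix A. Proof of Lemma 6.5

**A.1.** Put $k=\pi_i=\pi_{i+1}$ and $\omega=\zeta_i\zeta_{i+1}$. For $a>b$, put
$$[a,b]=y_{i,a}y_{i+1,b}-y_{i,b}y_{i+1,a}.$$
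Its leading term is $y_{i,a}y_{i+1,b}$, and $[a+p,b+p]=\omega[a,b]$.

Let $F'$ be the coefficient in $F$ of the part of $y^B$ which belongs to the rows other than $i$ and $i+1$. Each column of $\pi$ meets both of these two rows or neither. By Laplace expansion, $F'$ is therefore a linear combination of products $\omega^t\prod_{j=1}^k[a_j,b_j]$. The remaining part of $y^B$ is a monomial of largest weight in $F'$.

**A.2.** We apply a periodic version of the classical straightening law. Suppose that two factors of a product, after translation by multiples of $p$, have the form $[a,d]$ and $[b,c]$ with $a>b>c>d$. Then we use the Plücker relation
$$[a,d][b,c]=[a,c][b,d]-[a,b][c,d].$$
In both resulting products, $\sum_j(a_j-b_j)^2$ is smaller. After finitely many steps, no product has such a pair of factors.

In each product, translate the factors so that $0\le b_j<p$, and order the pairs $(b_j,a_j)$ lexicographically. The absence of nested pairs gives
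$$0\le b_1\le\dots\le b_k<p,\qquad a_1\le\dots\le a_k\le a_1+p .$$

The leading term $\omega^t\prod_jy_{i,a_j}y_{i+1,b_j}$ of such a product determines $t$ and $(b_j)$. It then determines the sum of the $a_j$ and the multiset of their residues. These in turn determine $(a_j)$. Indeed, $(a_j)$ consists of $k$ consecutive terms of the increasing list of all integers with these residues, taken with multiplicity, and moving this window by one step changes its sum by $p$.

**A.3.** Distinct normalized products thus have distinct leading terms. Every monomial of largest weight in $F'$ is therefore one of these leading terms. So the part of $y^B$ in rows $i$ and $i+1$ equals $\omega^t\prod_jy_{i,a_j}y_{i+1,b_j}$ for some integers $a_j>b_j$. We conclude that
$$\operatorname{gap}_i(B)=\sum_j(a_j-b_j-1)\ge\sum_j\langle a_j-b_j-1\rangle\ge g_i(B).\qquad\blacksquare$$
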